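\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=29mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\title[A Bernstein theorem for absolute minimisers]{A Bernstein theorem
for absolutely minimising Lipschitz functions on Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
An absolutely minimising real function of class $C^2$ on a whole
Hilbert space is affine. No growth condition is imposed, and local
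$C^{1,\alpha}$ regularity with $\alpha>1/2$ is enough. This extends
Aronsson's planar theorem of 1968 to every dimension, finite or
infinite. We deduce it from an explicit dimension-free inequality
that holds for all continuously differentiable absolute minimisers,
singular ones included. It bounds the slope of a chord by the norm
of the gradient at one endpoint and the measure of the set of
gradient norms attained at singular points. When that set is null,
we obtain a Harnack inequality for the gradient and an optimal
$C^{1,1/2}$ estimate, with absolute constants. In Euclidean spaces,
the gradient norms at the singular points of a nonaffine entire
infinity-harmonic function fill a set of infinite measure. The proof
is a two-point maximum principle in which one point follows a
streamline; the equation is never differentiated.
\end{abstract}
\maketitle

\section{Introduction}

Ciosmak \cite{Ciosmak} proved that Lipschitz data between Hilbert
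spaces always have absolutely minimising extensions, answering a
question of Naor and Sheffield \cite{NaorSheffield}. For targets of
dimension at least two he showed that, on connected domains, these
extensions are dense among the optimal ones. Absolute minimality is
thus a rigid condition only for real-valued functions, and there the
central questions concern regularity. Aronsson \cite{Aronsson68}
discovered that smoothness is already exceptional in the plane: an
entire absolute minimiser of class $C^2$ is affine, whatever its
growth. We prove this in every Hilbert space, under a weaker
regularity assumption, and we quantify the singularities that a
nonaffine function must have.

Let $\Omega$ be an open subset of a real Hilbert space $X$. We write
$S\Subset\Omega$ if $S$ is bounded and some uniform neighbourhood of
$S$ lies in $\Omega$. A function $u\colon\Omega\to\R$ is
\emph{absolutely minimising} if it is Lipschitz on every ball
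$B\Subset\Omega$ and
\begin{equation}\label{eq:am}
 \Lip(u,V)=\Lip(u,\partial V)
 \text{ for every nonempty open }V\Subset\Omega.
\end{equation}
In $\R^n$ these are the \emph{infinity-harmonic} functions, the
viscosity solutions of $\ip{D^2u\,Du}{Du}=0$; see
\cite{Jensen,CEG}. Infinite-dimensional sources are studied in
\cite{Gaspari}.

\begin{theorem}[Bernstein property]\label{thm:bernstein}
Let $X$ be a real Hilbert space and let $u\colon X\to\R$ be
absolutely minimising. If $u$ is of class $C^2$, or locally of class
$C^{1,\alpha}$ for some $\alpha>1/2$, then $u$ is affine.
\end{theorem}

Our main result applies to singular functions as well. Suppose that
$u$ is continuously Fr\'echet differentiable, and call
$\rho=\|Du\|$ its \emph{speed}. A point is \emph{regular} if, on some
neighbourhood of it, $Du$ has a modulus of continuity that is
$o(s^{1/2})$ as $s\to0$. The remaining points form the
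\emph{singular set} $\Sigma$, which is closed in $\Omega$. The set
of \emph{singular speeds} is
\begin{equation*}
 Z=\bigcup_{S\Subset\Omega}\cl\rho(\Sigma\cap S)\subset[0,\infty).
\end{equation*}
Countably many sets $S$ suffice in this union, so $Z$ is a Borel
set. In finite dimensions, $Z=\rho(\Sigma)$. We denote Lebesgue
measure on $\R$ by $|\cdot|$.

\begin{theorem}[Slope inequality]\label{thm:slope}
Let $u\colon\Omega\to\R$ be absolutely minimising and of class
$C^1$. If $B_R(x)\subset\Omega$ and $0<\|y-x\|<R/10$, then
\begin{equation}\label{eq:slope}
 \frac{|u(y)-u(x)|}{\|y-x\|}
 \leq\frac{\rho(x)+|Z\cap(\rho(x),\infty)|}{1-100\|y-x\|^2/R^2}.
\end{equation}
\end{theorem}

The right-hand side involves no norm of $u$ and no bound on its
regularity. Up to an error of second order, the speed can therefore
increase away from $x$ only through values that it takes on the
singular set. When those values are negligible, a single value of
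the gradient controls the function.

\begin{theorem}[Universal estimates]\label{thm:estimates}
There is an absolute constant $C$ with the following property. Let
$u\colon\Omega\to\R$ be absolutely minimising and of class $C^1$,
with $|Z|=0$. If $B_R(x)\subset\Omega$ and $\|y-x\|\leq R/C$, then
\begin{equation*}
 |\rho(y)-\rho(x)|\leq C\rho(x)\frac{\|y-x\|}{R},\qquad
 \|Du(y)-Du(x)\|\leq C\rho(x)\Bigl(\frac{\|y-x\|}{R}\Bigr)^{1/2}.
\end{equation*}
In particular, if $\Omega=X$, then $u$ is affine.
\end{theorem}

Both exponents are optimal (Example~\ref{ex:involute}). The first
estimate is a Harnack inequality for the speed. On a connected
domain it excludes critical points unless $u$ is constant.

Infinity-harmonic functions on $\R^n$ are now known to be locally
$C^{1,\alpha_n}$ for some $\alpha_n>0$ \cite{EvansSavin,OpenAI}.
Theorem~\ref{thm:slope} thus covers all of them, and gives the
following statement with no regularity hypothesis.

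\begin{corollary}\label{cor:entire}
If $u\colon\R^n\to\R$ is infinity-harmonic and not affine, then
$|\rho(\Sigma)|=\infty$. In particular, $\Sigma$ has positive
Hausdorff dimension.
\end{corollary}

The closest earlier work is that of Evans \cite{Evans}, who proved a
Harnack inequality for the speed of solutions of class $C^4$ by
differentiating the equation. Yu \cite{Yu} showed that nonconstant
$C^2$ solutions have no critical points. The rigidity of entire
$C^4$ solutions belongs to that line of work and is not claimed
here. To our knowledge, the Bernstein property for $C^2$ solutions
was open in dimensions $n\geq3$, and no estimate of the form
\eqref{eq:slope} was available. Under growth restrictions, no
smoothness is needed: entire Lipschitz solutions are affine by Savin
\cite{Savin} in the plane, and by the estimate of \cite{OpenAI} in
$\R^n$. Xu \cite{Xu} proved $C^{1,1/3}$ regularity in the plane and
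described the planar solutions of polynomial growth.

Our results stop short of the exponent $1/3$. We do not prove the
conjectured $C^{1,1/3}$ regularity in dimensions $n\geq3$. Nor do we
decide whether Theorem~\ref{thm:bernstein} holds for
$1/3<\alpha\leq1/2$; it fails for $\alpha=1/3$
(Example~\ref{ex:aronsson}).

We outline the proof of Theorem~\ref{thm:slope}. If $\Sigma$ is
empty, we maximise
\begin{equation*}
 u(y)-u(x)-\rho(x)\phi(x,y),
\end{equation*}
where $\phi$ is a strictly convex function of the distance, suitably
localised. Doubling of variables is a classical source of gradient
bounds \cite{IshiiLions,AndrewsClutterbuck}; here the unknown speed
serves as the coefficient of the barrier. At a positive maximum the
speed is touched from below at $x$. It is constant along streamlines,
and the streamline through $x$ bends towards higher speeds. The
first-order condition shows that it bends towards $y$, and it does so
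fast enough to increase the function being maximised. For general
$\Sigma$, we replace $\rho$ by a function of $\rho$ that is locally
constant near the singular speeds. The maximum then avoids $\Sigma$,
and the cost is the measure appearing in \eqref{eq:slope}.

Section~\ref{sec:preliminaries} collects the consequences of
\eqref{eq:am} that we use. Sections~\ref{sec:streamlines}
and~\ref{sec:barrier} treat the streamlines and the barrier, and
Section~\ref{sec:slope} combines them. The remaining results are
derived in Section~\ref{sec:estimates}. Section~\ref{sec:examples}
contains the examples.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Cones and slopes}
The facts in this subsection go back to \cite{Jensen,CEG}. We include
their short proofs, since balls in $X$ need not be compact. Let $u$
be absolutely minimising on $\Omega$; then so is $-u$. Where $Du$
exists and is nonzero, we put $\nu=Du/\rho$.

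\begin{lemma}[Comparison with cones]\label{lem:cones}
Let $V\Subset\Omega$ be open, let $z\in X\setminus V$, and let
$c=a\|\cdot-z\|+b$ with $a\geq0$. If $u\leq c$ on $\partial V$, then
$u\leq c$ in $V$.
\end{lemma}
\begin{proof}
Suppose that $W=\{x\in V\mid u(x)>c(x)\}$ is nonempty. Since $u=c$
on $\partial W$, \eqref{eq:am} gives $\Lip(u,\cl W)\leq a$. Take
$x\in W$, and let $x'$ be the first point of $\partial W$ on the
segment from $x$ to $z$. Then $u(x)\leq c(x')+a\|x-x'\|=c(x)$, a
contradiction.
\end{proof}

For $B_r(x)\Subset\Omega$, define
\begin{equation*}
 S^\pm(x,r)=\sup_{\|z-x\|=r}\frac{\pm(u(z)-u(x))}{r}.
\end{equation*}
These numbers are nonnegative, by Lemma~\ref{lem:cones} with $a=0$.
The same lemma on the punctured ball gives
\begin{equation}\label{eq:slopes}
 \pm(u(z)-u(x))\leq S^\pm(x,r)\|z-x\|\text{ for }z\in B_r(x),
 \qquad S^\pm(x,r)\geq\rho(x),
\end{equation}
the last inequality holding whenever $u$ is differentiable at $x$.

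\begin{lemma}[Upper tests]\label{lem:viscosity}
Let $p\in X\setminus\{0\}$ and let $Q$ be a bounded quadratic form
on $X$. If
\begin{equation*}
 u(y+z)\leq u(y)+\ip pz+\tfrac12Q[z]+o(\|z\|^2)\text{ as }z\to0,
\end{equation*}
then $Q[p]\geq0$.
\end{lemma}
\begin{proof}
Put $e=p/\|p\|$ and write $z=se+z'$ with $z'\perp e$. If $Q[e]<0$,
there are $c,M>0$ such that $Q[z]\leq-2cs^2+M\|z'\|^2$. For
$\ell=\|p\|/(M+2c)$, consider the cone
\begin{equation*}
 K(z)=\|p\|(\|z+\ell e\|-\ell)
 =\ip pz+\tfrac12(M+2c)\|z'\|^2+o(\|z\|^2).
\end{equation*}
We have $u(y+z)-u(y)-K(z)\leq-c\|z\|^2+o(\|z\|^2)$. The left-hand
side vanishes at $z=0$ and has negative supremum on small spheres,
contrary to Lemma~\ref{lem:cones}.
\end{proof}

\subsection{A variational principle}
Maxima will be produced by the following theorem \cite{Stegall}; see
also \cite[Chapter~1]{CLSW} for Hilbert spaces.

\begin{theorem}[Stegall]\label{thm:stegall}
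Let $K$ be a nonempty closed bounded subset of a real Hilbert space,
and let $f\colon K\to\R$ be upper semicontinuous and bounded above.
There are vectors $\xi$ of arbitrarily small norm such that
$f-\ip\xi\cdot$ attains its maximum on $K$.
\end{theorem}

\section{Streamlines at regular points}\label{sec:streamlines}

For a smooth solution, the speed is constant on each integral curve
of $\nu$, and the curvature vector of that curve is $D\rho/\rho$. We
need both facts at a regular point, where $\rho$ is not known to be
differentiable. Peano's theorem fails in infinite dimensions, so we
work with approximate integral curves.

Throughout this section, $u$ is absolutely minimising and of class
$C^1$, and $x_0$ is a regular point with $\rho_0=\rho(x_0)>0$. Put
$\nu_0=\nu(x_0)$. Choose a ball $U\Subset\Omega$ about $x_0$ on which
$\rho\geq\rho_0/2$ and on which $Du$, $\rho$ and $\nu$ have a common
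nondecreasing modulus of continuity $\omega(s)=o(s^{1/2})$. Then
\begin{equation*}
 \varepsilon(t)=\frac{\omega(2t^2)+2t^2}{t}\longrightarrow0
 \text{ as }t\downarrow0.
\end{equation*}
Fix $t_0\in(0,1)$ such that $B_{6t_0}(x_0)\subset U$ and
$\varepsilon<1$ on $(0,t_0]$.

For $0<\eta\leq1$, an \emph{$\eta$-streamline} is a piecewise affine
curve $\gamma$ in $U$ with $\|\dot\gamma-\nu(\gamma)\|\leq\eta$ away
from its corners. Euler polygons provide $\eta$-streamlines on
$[-t_0,t_0]$ with any prescribed $\gamma(0)\in B_{t_0}(x_0)$.

Let $0<t\leq t_0$, and let $\gamma_1,\gamma_2$ be $t^2$-streamlines
on $[-t,t]$ or on $[0,t]$ whose difference
$\Delta=\gamma_1-\gamma_2$ satisfies $\|\Delta(0)\|\leq t^2$. As long
as $\|\Delta\|\leq2t^2$, we have
$\|\dot\Delta\|\leq t\varepsilon(t)$. Hence, on the whole interval,
\begin{equation}\label{eq:separation}
 \|\Delta(s)-\Delta(0)\|\leq t^2\varepsilon(t),\qquad
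 \|\nu(\gamma_1(s))-\nu(\gamma_2(s))\|\leq t\varepsilon(t).
\end{equation}

\begin{lemma}[Conservation of speed]\label{lem:speed}
For every $\theta>0$ there is $\eta>0$ such that
$\osc(\rho\circ\gamma)\leq\theta$ for every $\eta$-streamline
$\gamma$ on $[-t_0,t_0]$ with $\gamma(0)\in B_{t_0}(x_0)$.
\end{lemma}
\begin{proof}
We first construct one curve along which the speed hardly decreases.
Let $x\in B_{5t_0}(x_0)$ and $0<\delta<r<t_0$, and put $S=S^+(x,r)$.
Choose a unit vector $e$ such that $z=x+re$ satisfies
$u(z)-u(x)\geq rS-\delta^2$. By \eqref{eq:slopes},
\begin{equation*}
 u(z)-u(z-\delta e)\geq rS-\delta^2-(r-\delta)S=\delta(S-\delta),
\end{equation*}
and so $\rho(z)\geq\rho(x)-\delta-\omega(\delta)$. Moreover,
$r\rho(x)-\delta^2\leq r\rho(x)\ip{\nu(x)}e+r\omega(r)$, which gives
\begin{equation*}
 \tfrac12\rho(x)\|e-\nu(x)\|^2\leq\omega(r)+r.
\end{equation*}
Let $0<\tau\leq t_0$. Starting from any point of $B_{3t_0}(x_0)$,
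take $N$ such steps with $r=\tau/N$, choosing first $N$ large and
then $\delta$ small. The resulting polygon is a $\tau^2$-streamline
on $[0,\tau]$, and its final speed is at least its initial speed
minus $\tau^2$.

Now let $\gamma$ be as in the statement, with $\eta=\tau^2$, and let
$[a,a+\tau]\subset[-t_0,t_0]$. Start the polygon at $\gamma(a)$. By
\eqref{eq:separation}, it ends within $\tau^2$ of $\gamma(a+\tau)$.
Therefore
\begin{equation*}
 \rho(\gamma(a+\tau))\geq\rho(\gamma(a))-\tau^2-\omega(\tau^2)
 \geq\rho(\gamma(a))-\tau\varepsilon(\tau).
\end{equation*}
Applying this to $-u$ and the reversed curve, we get
$|\rho(\gamma(a+\tau))-\rho(\gamma(a))|\leq\tau\varepsilon(\tau)$.
Subdivision yields
$\osc(\rho\circ\gamma)\leq2t_0\varepsilon(\tau)+\omega(2\tau)$, which
tends to zero with $\tau$.
\end{proof}

The next lemma shows that a one-sided bound on the speed determines
the curvature. We compare the increments of $u$ along two streamlines
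of length $t$ that start a distance $t^2$ apart.

\begin{lemma}[Curvature from a lower test]\label{lem:curvature}
Suppose that $g\in X$ satisfies
\begin{equation}\label{eq:lower-test}
 \rho(x_0+h)\geq\rho_0+\ip gh-o(\|h\|)\text{ as }h\to0.
\end{equation}
Then $\ip g{\nu_0}=0$, and there are points $x_t$, defined for small
$t$ of either sign, such that
\begin{equation*}
 \begin{gathered}
 x_t=x_0+t\nu_0+\frac{t^2}{2\rho_0}g+o(t^2),\\
 u(x_t)=u(x_0)+t\rho_0+o(t^2),\qquad \rho(x_t)=\rho_0+o(t^2).
 \end{gathered}
\end{equation*}
\end{lemma}
\begin{proof}
Fix a small $t>0$, and choose $\eta\leq t^3$ as in
Lemma~\ref{lem:speed} for $\theta=t^3$. Let $\gamma$ be an
$\eta$-streamline with $\gamma(0)=x_0$. For $\|h\|=t^2$, let
$\gamma_h$ be one with $\gamma_h(0)=x_0+h$. Put
\begin{equation*}
 n=\nu\circ\gamma,\quad n_h=\nu\circ\gamma_h,\quad
 \Delta=\gamma_h-\gamma,\quad
 \beta=\sup_{|s|\leq t}\|n(s)-\nu_0\|.
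\end{equation*}
All errors below refer to $t\downarrow0$ and are uniform in $h$ and
in $|s|\leq t$. Conservation of speed gives
\begin{equation}\label{eq:increments}
 \begin{aligned}
 u(\gamma(s))-u(x_0)&=s\rho_0+O(t^4),\\
 u(\gamma_h(s))-u(x_0+h)&=s\rho(x_0+h)+O(t^4).
 \end{aligned}
\end{equation}
By \eqref{eq:separation}, $\|\Delta\|\leq2t^2$ and
$\|n_h-n\|=o(t)$. Since $t^2\omega(2t^2)=o(t^3)$, Taylor's formula
gives
\begin{equation*}
 u(\gamma_h(s))-u(\gamma(s))=\rho_0\ip{n(s)}{\Delta(s)}+o(t^3).
\end{equation*}
Subtract the case $s=0$ and use \eqref{eq:increments} to obtain
\begin{equation}\label{eq:variation}
 s\bigl(\rho(x_0+h)-\rho_0\bigr)
 =\rho_0\ip{n(s)-\nu_0}h+\rho_0\ip{n(s)}{\Delta(s)-h}+o(t^3).
\end{equation}
As $n$ and $n_h$ are unit vectors, for $|\tau|\leq t$ we have
\begin{equation*}
 \ip{n(s)}{n_h(\tau)-n(\tau)}
 =\ip{n(s)-n(\tau)}{n_h(\tau)-n(\tau)}
  -\tfrac12\|n_h(\tau)-n(\tau)\|^2=o(t)(\beta+t).
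\end{equation*}
Also $\dot\Delta=n_h-n+O(t^3)$. Integration shows that the last inner
product in \eqref{eq:variation} is $o(t^2)(\beta+t)$. For $s\geq0$,
\eqref{eq:lower-test} now gives
\begin{equation*}
 \ip{\rho_0(n(s)-\nu_0)-sg}h\geq-o(t^2)(\beta+t).
\end{equation*}
For $s\leq0$, the left-hand side is at most $o(t^2)(\beta+t)$. The
curve $\gamma$ does not depend on $h$, and the direction of $h$ is
arbitrary. In both cases, therefore,
\begin{equation*}
 \|\rho_0(n(s)-\nu_0)-sg\|=o(1)(\beta+t).
\end{equation*}
Taking the supremum over $s$ yields $\beta=O(t)$, and then
$n(s)=\nu_0+sg/\rho_0+o(t)$. Since $\|n(t)\|=1$, this forces
$\ip g{\nu_0}=0$. Set $x_{\pm t}=\gamma(\pm t)$. The first asserted
expansion follows by integrating $\dot\gamma=n+O(t^3)$, the second
from \eqref{eq:increments}, and the third from the choice of $\eta$.
\end{proof}

\section{A barrier for pairs of points}\label{sec:barrier}

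For $x$ in the open unit ball $B$ of $X$ and $y\ne x$, write
\begin{equation*}
 d=\frac{1-\|x\|^2}2,\qquad r=\|y-x\|,\qquad e=\frac{y-x}r,\qquad
 w=\frac{25r^2}{d^2}.
\end{equation*}
Let $\mathcal D$ be the open set of such pairs with $w<1$. It is
contained in $B\times B$, since $d\leq1-\|x\|$. On $\mathcal D$, put
\begin{equation*}
 m=\frac1{1-w},\qquad \phi(x,y)=rm.
\end{equation*}
We denote the partial gradients by $\phi_x,\phi_y$, and the value of
the Hessian as a quadratic form on $X\times X$ by
$D^2\phi[\cdot,\cdot]$. In the next lemma, the quotient is the gain
that the curvature of a streamline will provide.

\begin{lemma}[The barrier inequality]\label{lem:barrier}
On $\mathcal D$ we have $\phi_y=(1+w)m^2e$ and $\|\phi_x\|\geq m^2$.
If $\nu$ is a unit vector with $|\ip\nu{\phi_x}|\leq m$, then
\begin{equation}\label{eq:barrier}
 D^2\phi[\nu,\ip\nu ee]
 \leq\frac{\|\phi_x\|^2-\ip\nu{\phi_x}^2}{\phi}-\frac{w^2}{4r}.
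\end{equation}
\end{lemma}
\begin{proof}
Regard $\phi$ as a function $\Phi(r,d)$, and put $A=\Phi_r$ and
$E=-\Phi_d$. Direct differentiation gives
\begin{equation*}
 A=(1+w)m^2,\qquad
 E=\frac25w^{3/2}m^2=\frac{2dw^2m^2}{25r},\qquad
 \Phi_{dd}=\frac{(6+2w)w^2m^3}{25r}.
\end{equation*}
Thus $\phi_y=Ae$ and $\phi_x=-Ae+Ex$, so
$\|\phi_x\|\geq A-E\geq m^2$.

Put $\sigma=(1-\ip\nu e^2)^{1/2}$. The hypothesis on $\nu$ gives
$A|\ip\nu e|\leq m+E$, whence
\begin{equation*}
 |\ip\nu e|\leq\frac{1-w+\frac25w}{1+w}\leq1-\frac45w,
 \qquad \sigma\geq\frac45w^{1/2}.
\end{equation*}
Along the line $t\mapsto(x+t\nu,y+t\ip\nu ee)$, at $t=0$, we have
$\dot r=0$, $\ddot r=\sigma^2/r$, $|\dot d|\leq1$ and $\ddot d=-1$.
Since $d\leq1/2$, it follows that
\begin{equation}\label{eq:hessian}
 rD^2\phi[\nu,\ip\nu ee]\leq A\sigma^2+r\Phi_{dd}+rE
 \leq A\sigma^2+\frac9{25}w^2m^3.
\end{equation}
The component of $\phi_x$ orthogonal to $\nu$ has norm at least
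$A\sigma-E>0$. Using $A/m-1=2wm$ and $A\geq m^2$, we obtain
\begin{equation*}
 \begin{aligned}
 r\,\frac{\|\phi_x\|^2-\ip\nu{\phi_x}^2}{\phi}-A\sigma^2
 &\geq\frac{A^2\sigma^2-2AE\sigma}m-A\sigma^2\\
 &=A\sigma wm\Bigl(2\sigma-\frac45w^{1/2}\Bigr)
 \geq\frac{16}{25}w^2m^3.
 \end{aligned}
\end{equation*}
Together with \eqref{eq:hessian} and $7m^3/25\geq1/4$, this proves
\eqref{eq:barrier}.
\end{proof}

\section{The slope inequality}\label{sec:slope}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
It suffices to treat balls $B_R(x)\Subset\Omega$, since smaller radii
may be increased to $R$. Translating, and dividing both distances and
values by $R$, leaves the speeds unchanged. We may thus assume that
the ball is $B$. Put $L=\Lip(u,B)$.

\emph{Removing the singular speeds.}
The set $Z_0=\{0\}\cup\cl\rho(\Sigma\cap B)$ is compact and lies in
$Z\cup\{0\}$. Given $\varepsilon>0$, choose a smooth compactly
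supported $\chi\colon\R\to[0,1]$, equal to one near $Z_0$, with
$\int\chi\leq|Z_0|+\varepsilon$. For $t\geq0$, define
\begin{equation*}
 \Lambda(t)=t+\varepsilon+\int_t^\infty\chi.
\end{equation*}
Then $0\leq\Lambda'\leq1$, the derivative vanishes near $Z_0$, and
\begin{equation}\label{eq:Lambda}
 t+\varepsilon\leq\Lambda(t)\leq t+|Z\cap(t,\infty)|+2\varepsilon.
\end{equation}
At every $x\in B$ we have
\begin{equation}\label{eq:chain}
 \Lambda(\rho(x+h))-\Lambda(\rho(x))
 =\Lambda'(\rho(x))\bigl(\rho(x+h)-\rho(x)\bigr)+o(\|h\|).
\end{equation}
Indeed, if $x\in\Sigma$, then $\Lambda\circ\rho$ is constant near $x$
and $\Lambda'(\rho(x))=0$. If $x$ is regular, the Taylor remainder is
$O(|\rho(x+h)-\rho(x)|^2)=o(\|h\|)$.

We shall prove that
\begin{equation}\label{eq:claim}
 \Theta(x,y)=u(y)-u(x)-\Lambda(\rho(x))\phi(x,y)\leq0
 \text{ on }\mathcal D.
\end{equation}
At $x=0$ we have $w=100\|y\|^2$. Hence \eqref{eq:claim}, applied to
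$u$ and $-u$, gives \eqref{eq:slope} by \eqref{eq:Lambda} as
$\varepsilon\to0$.

\emph{A maximum point.}
We have $\Theta\leq r(L-\varepsilon m)$. Suppose that
$\sup\Theta=2\delta>0$, and let
$K=\{(x,y)\in\mathcal D\mid\Theta(x,y)\geq\delta\}$. On $K$,
\begin{equation*}
 r\geq\delta/L,\qquad d\geq5r,\qquad w\geq100r^2,\qquad
 m\leq L/\varepsilon.
\end{equation*}
Thus $K$ is closed and bounded in $X\times X$. On $K$, the first two
derivatives of $\phi$ are bounded, and $\phi$, $m-1$ and $w^2/r$ are
bounded away from zero.

Let $\eta>0$ be small. By Theorem~\ref{thm:stegall}, there are
$a,b\in X$ of norm at most $\eta$ such that
$\Theta(x',y')-\ip a{x'}-\ip b{y'}$ attains its maximum over $K$ at
some pair $(x,y)$. For small $\eta$ we have $\Theta(x,y)>\delta$, so
this is a local maximum in $X\times X$. Put
\begin{equation*}
 \lambda=\Lambda(\rho(x))\geq\varepsilon,\qquad
 \psi(x',y')=\phi(x',y')+\frac{\ip a{x'-x}+\ip b{y'-y}}\lambda.
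\end{equation*}
For $(x',y')$ near $(x,y)$, maximality reads
\begin{equation}\label{eq:maximum}
 \begin{aligned}
 u(y')-u(y)\leq{}&u(x')-u(x)
  +\lambda\bigl(\psi(x',y')-\psi(x,y)\bigr)\\
 &+\bigl(\Lambda(\rho(x'))-\lambda\bigr)\phi(x',y').
 \end{aligned}
\end{equation}
From now on, $\phi$ and all derivatives are evaluated at $(x,y)$. The
gradients of $\psi$ and $\phi$ differ by $O(\eta)$, with a constant
independent of the maximum point, and their Hessians agree.

\emph{The first-order condition.}
Put $v=Du(x)+\lambda\psi_x$ and $k=\Lambda'(\rho(x))$. Since
$\lambda\geq\rho(x)$, Lemma~\ref{lem:barrier} gives
$\|v\|\geq\lambda(m^2-1-O(\eta))>0$ for small $\eta$. Taking $y'=y$
in \eqref{eq:maximum} and using \eqref{eq:chain}, we find
\begin{equation*}
 k\bigl(\rho(x+h)-\rho(x)\bigr)\geq-\frac{\ip vh}\phi-o(\|h\|).
\end{equation*}
As $v\ne0$, we must have $k>0$. Hence $\rho(x)\notin Z_0$: the point
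$x$ is regular and $\rho(x)>0$. Lemma~\ref{lem:curvature} applies at
$x$ with $g=-v/(k\phi)$. Writing $\nu=\nu(x)$, it gives
$\ip v\nu=0$, that is,
\begin{equation}\label{eq:tangency}
 \lambda\ip{\psi_x}\nu=-\rho(x).
\end{equation}
In particular $|\ip{\psi_x}\nu|\leq1$, and $v/\lambda$ is the
component of $\psi_x$ orthogonal to $\nu$. Put
\begin{equation*}
 G=\frac{\|\psi_x\|^2-\ip{\psi_x}\nu^2}\phi.
\end{equation*}
Since $k\leq1$ and $\lambda\geq\rho(x)$,
\begin{equation}\label{eq:gain}
 \frac{\ip{\psi_x}g}{\rho(x)}=-\frac\lambda{k\rho(x)}\,G\leq-G.
\end{equation}

\emph{The second-order condition.}
In \eqref{eq:maximum}, let $x'$ be the point $x_t$ given by
Lemma~\ref{lem:curvature}, and let $y'=y+z$. The last term is
$o(t^2)$, and the terms linear in $t$ cancel by \eqref{eq:tangency}.
By \eqref{eq:gain}, we are left with
\begin{equation*}
 u(y+z)-u(y)\leq\lambda\ip{\psi_y}z
 +\frac\lambda2\bigl(D^2\phi[t\nu,z]-t^2G\bigr)+o(t^2+\|z\|^2).
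\end{equation*}
For small $\eta$, the vector $\psi_y$ is nonzero and
$e'=\psi_y/\|\psi_y\|$ satisfies $\|e'-e\|=O(\eta)$. Fix $\tau\ne0$
and substitute $t=\ip{e'}z/\tau$. The resulting inequality is an
upper test for $u$ at $y$, which need not be a regular point.
Lemma~\ref{lem:viscosity} shows that its quadratic part is
nonnegative at $z=\tau e'$. Thus
\begin{equation*}
 D^2\phi[\nu,\tau e']\geq G.
\end{equation*}
By continuity this holds for $\tau=0$ too. Choosing $\tau=\ip\nu e$,
we obtain
\begin{equation*}
 D^2\phi[\nu,\ip\nu ee]
 \geq\frac{\|\phi_x\|^2-\ip\nu{\phi_x}^2}\phi-O(\eta),
 \qquad |\ip\nu{\phi_x}|\leq1+O(\eta).
\end{equation*}
Since $m-1$ and $w^2/r$ are bounded away from zero on $K$, this
contradicts Lemma~\ref{lem:barrier} when $\eta$ is small enough.
Hence \eqref{eq:claim} holds.
\end{proof}

\section{Universal estimates and entire solutions}\label{sec:estimates}

When $|Z|=0$, the slope at radius $r$ exceeds the speed by a relative
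amount $O(r^2)$. Two cones with vertices at distance $r$ then confine
the function, up to an error $O(r^3)$, on a ball of radius $r^2$.
This is the anisotropic scaling of Evans and Savin \cite{EvansSavin}.

\begin{proof}[Proof of Theorem~\ref{thm:estimates}]
We may take $R=1$. The letter $C$ denotes absolute constants.
Theorem~\ref{thm:slope} gives
\begin{equation}\label{eq:excess}
 |u(q+h)-u(q)|\leq\rho(q)(1+C\|h\|^2)\|h\|
 \qquad(q\in B_{1/2}(x),\ \|h\|\leq1/40).
\end{equation}
Fix $q\in B_{1/4}(x)$. We claim that, for $\|h\|\leq10^{-4}$,
\begin{gather}
 |u(q+h)-u(q)-\ip{Du(q)}h|\leq C\rho(q)\|h\|^{3/2},
 \label{eq:taylor}\\
 \rho(q)\leq(1+C\|h\|)\rho(q+h).\label{eq:harnack}
\end{gather}
If $\rho(q)=0$, both follow at once from \eqref{eq:excess}.
Otherwise, multiply $u$ by a constant so that $\rho(q)=1$.

Let $0<r\leq1/100$. By \eqref{eq:slopes}, there are unit vectors
$e_r^\pm$ such that $z^\pm=q\pm re_r^\pm$ satisfy
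\begin{equation*}
 \pm(u(z^\pm)-u(q))\geq r(1-r^2).
\end{equation*}
As $\cl B_r(z^\pm)\subset\cl B_{2r}(q)$, \eqref{eq:slopes} and
\eqref{eq:excess} give
\begin{equation*}
 \rho(z^\pm)\leq S^\pm(z^\pm,r)
 \leq\frac{2r(1+Cr^2)-r(1-r^2)}r\leq1+Cr^2.
\end{equation*}
For $\|h\|\leq r^2$ we also have
\begin{equation}\label{eq:distances}
 \|q+h-z^\pm\|\leq r\mp\ip{e_r^\pm}h+\tfrac12r^3.
\end{equation}
Applying \eqref{eq:excess} at $z^+$ and at $z^-$, we obtain
\begin{equation*}
 \ip{e_r^+}h-Cr^3\leq u(q+h)-u(q)\leq\ip{e_r^-}h+Cr^3
 \qquad(\|h\|\leq r^2).
\end{equation*}
It follows that $\|e_r^+-e_r^-\|\leq Cr$ and, comparing the radii $r$
and $r/2$, that $\|e_r^+-e_{r/2}^+\|\leq Cr$. Differentiability at
$q$ shows that $e_r^+\to Du(q)$ as $r\to0$. Summing over dyadic radii
gives $\|e_r^+-Du(q)\|\leq Cr$, and \eqref{eq:taylor} follows on
taking $r^2=\|h\|$.

With the same choice of $r$, apply \eqref{eq:excess} at $q+h$ and use
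\eqref{eq:distances}:
\begin{equation*}
 \begin{aligned}
 2r(1-r^2)&\leq u(z^+)-u(z^-)\\
 &\leq\rho(q+h)(1+Cr^2)\bigl(2r+\ip{e_r^--e_r^+}h+r^3\bigr)
 \leq2r(1+Cr^2)\rho(q+h).
 \end{aligned}
\end{equation*}
This proves \eqref{eq:harnack}.

Using \eqref{eq:harnack} with $q=x$ and with $q=y$ gives the estimate
for the speed. Next put $s=\|y-x\|$. By \eqref{eq:taylor} at $x$ and
at $y$, for $\|h\|\leq s$ the increment $u(y+h)-u(y)$ is within
$C\rho(x)s^{3/2}$ of both $\ip{Du(x)}h$ and $\ip{Du(y)}h$. This gives
the estimate for the gradient. If $\Omega=X$, letting $R\to\infty$
shows that $Du$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bernstein}]
Under either hypothesis every point is regular, so $Z=\emptyset$ and
Theorem~\ref{thm:estimates} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entire}]
We use the theorem of \cite{OpenAI}: for $n\geq3$ there are
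$\alpha_n>0$ and $C_n$ such that every infinity-harmonic function on
$\R^n$ is of class $C^1$ and satisfies
\begin{equation*}
 [Du]_{C^{0,\alpha_n}(B_r(0))}
 \leq C_nr^{-1-\alpha_n}\osc_{B_{2r}(0)}u\qquad(r>0).
\end{equation*}
Adding dummy variables gives the same for $n\leq2$. If
$|\rho(\Sigma)|<\infty$, let $R\to\infty$ in \eqref{eq:slope} to get
\begin{equation*}
 |u(y)-u(0)|\leq\bigl(\rho(0)+|\rho(\Sigma)|\bigr)\|y\|
 \qquad(y\in\R^n).
\end{equation*}
The H\"older estimate then forces $Du$ to be constant. Finally,
$\rho$ is locally $\alpha_n$-H\"older, so it maps every set of
Hausdorff dimension less than $\alpha_n$ to a null set.
\end{proof}

\section{Examples and the vector-valued case}\label{sec:examples}

The hypothesis $|Z|=0$ allows a whole hypersurface of singular
points. The first example is of this kind.

\begin{example}[Optimality of the estimates]\label{ex:involute}
In polar coordinates on the half-plane $\{x_1>0\}$, let
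\begin{equation*}
 u=\begin{cases}
 \theta&\text{if }r\leq1,\\
 \theta+\sqrt{r^2-1}-\arccos(1/r)&\text{if }r>1.
 \end{cases}
\end{equation*}
For $r>1$ we have $u_r=\sqrt{r^2-1}/r$. Thus $u$ is of class $C^1$,
with $\rho=\max\{1/r,1\}$, and it is a classical solution away from
the unit circle. At a point of that circle with angle $\theta_0$, the
gradient is the unit tangent. Along the tangent line, parametrised by
arclength,
\begin{equation*}
 u=\theta_0+\arctan s+|s|-\arctan|s|=\theta_0+s+O(|s|^3).
\end{equation*}
Both viscosity inequalities follow, so $u$ is absolutely minimising.
Here $\Sigma$ is the semicircle and $Z=\{1\}$. Across $\Sigma$, the
gradient is exactly $1/2$-H\"older, and the speed is Lipschitz but
not differentiable. On the axis $\theta=0$, for $r<1$, the quantity
$\|D\log\rho\|$ equals the reciprocal of the distance to the
boundary.
\end{example}

\begin{example}[Aronsson's function]\label{ex:aronsson}
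The function $|x_1|^{4/3}-|x_2|^{4/3}$ is infinity-harmonic on $\R^n$
for $n\geq2$ and is of class $C^{1,1/3}$ \cite{Aronsson84}. Its
singular set is $\{x_1x_2=0\}$, and $Z=[0,\infty)$. Hence
Theorem~\ref{thm:bernstein} fails for $\alpha=1/3$, and the term
involving $Z$ cannot be omitted from \eqref{eq:slope}.
\end{example}

The dimension of the target matters here just as it does for
uniqueness in \cite{Ciosmak}. The next map is the one used by
Sheffield and Smart \cite{SheffieldSmart} to exhibit nonuniqueness.

\begin{example}[Planar targets]\label{ex:vector}
Let $u(z)=z^2$ on $\mathbb C$, and let $V$ be nonempty, bounded and
open. The Lipschitz ratio of a pair $z\ne z'$ is $|z+z'|$. A point of
$\cl V$ of largest modulus is a nonisolated point of $\partial V$, so
\begin{equation*}
 \Lip(u,V)=2\sup_{z\in V}|z|=\Lip(u,\partial V).
\end{equation*}
Thus $u$ is an entire real-analytic map satisfying \eqref{eq:am}. It
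is not affine and has a critical point. None of
Theorems~\ref{thm:bernstein}--\ref{thm:estimates} extends to targets
of dimension at least two.
\end{example}

The exponent $1/2$ enters the proof of Theorem~\ref{thm:slope} only
through Section~\ref{sec:streamlines} and the expansion
\eqref{eq:chain}. It remains open here whether the theorem persists
when regular points are defined by a modulus $o(s^{1/3})$. By
Example~\ref{ex:aronsson}, that threshold would be optimal.

\end{document}
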